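\documentclass[10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Pee}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{The number of graphs in an addable minor-closed class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the number of labelled graphs on $n$ vertices in any proper addable minor-closed class is asymptotic to $c\,n^{-\alpha}\gamma^n n!$, where $\alpha$ is one of $5/2$, $8/3$ and $7/2$. This applies, for instance, to the $K_t$-minor-free graphs for every $t\ge3$ and to the linklessly embeddable graphs. It follows from a dichotomy for the $2$-connected members of an arbitrary proper minor-closed class: either the second derivative of their generating function diverges at its radius of convergence, or they are counted with the exponent $7/2$ of planar graphs. As an application, the convergence law for monadic second-order logic holds for every finite union of proper addable minor-closed classes.

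\vspace{1ex}
{\em Keywords:} asymptotic enumeration, graph minors, random graphs, logical limit laws.
\end{abstract}

\section{Introduction}

A minor-closed class of graphs is \emph{proper} if it omits some graph, and \emph{addable} if all its minimal excluded minors are $2$-connected. For such a class $\Gcal$ we write $\Gcal_n$ for its members on the vertex set $\{1,\dots,n\}$, and $\Ccal_n$ for the connected ones.

There are two kinds of results about these classes. The first kind applies to all of them. By work of McDiarmid, Steger and Welsh~\cite{MSW} and of Norine, Seymour, Thomas and Wollan~\cite{NSTW}, a proper addable class has $|\Gcal_n|=e^{o(n)}\gamma^nn!$ for some constant $\gamma$. McDiarmid~\cite{McD} showed that $|\Gcal_n|/(n|\Gcal_{n-1}|)$ converges. On this basis Heinig, M\"uller, Noy and Taraz~\cite{HMNT} proved the zero-one law for $\Ccal_n$ and the convergence law for $\Gcal_n$ in monadic second-order logic (MSO). These results leave the factor $e^{o(n)}$ undetermined.

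The second kind gives precise asymptotics, for classes whose generating function can be computed. The missing factor is of order $n^{-5/2}$ for forests and for outerplanar and series-parallel graphs~\cite{BGKN}. It is of order $n^{-7/2}$ for planar graphs, by the theorem of Gim\'enez and Noy~\cite{GN}, and for $K_{3,3}$-minor-free graphs~\cite{GGNW}. The work closest to ours is that of Gim\'enez, Noy and Ru\'e~\cite{GNR}. They treat classes defined by their $3$-connected components, assuming that the singular behaviour of those components is known, and they also find the exponent $8/3$ in a borderline case. For most classes no such description is available.

We show that the precise form of the asymptotics is the same for all addable classes. Let $\Bcal$ consist of $K_2$ and the $2$-connected graphs in $\Gcal$. Let $B$ be its exponential generating function and $R$ the radius of convergence of $B$. Put $\nu:=RB''(R)$, with $\nu:=\infty$ if $R=\infty$.

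\begin{theorem}\label{thm:main}
Let $\Gcal$ be a proper, addable, minor-closed class. There are constants $c,c',\gamma>0$ such that
\[
|\Gcal_n|\sim c\,n^{-\alpha}\gamma^nn!,\qquad |\Ccal_n|\sim c'\,n^{-\alpha}\gamma^nn!,\qquad\text{where}\quad
\alpha=\begin{cases}5/2&\text{if }\nu>1,\\ 8/3&\text{if }\nu=1,\\ 7/2&\text{if }\nu<1.\end{cases}
\]
\end{theorem}

When $\nu>1$ the class is called \emph{subcritical}, and the conclusion is well known~\cite{DFKKR}. When $\nu\le1$ the asymptotics depend on the coefficients of $B$, which could a priori be very irregular. The next theorem determines them. It does not require addability.

\begin{theorem}\label{thm:blocks}
Let $\Gcal$ be a proper minor-closed class with $R<\infty$ and $B''(R)<\infty$. Then $\Gcal$ contains all planar graphs, and $|\Bcal_n|\sim c\,n^{-7/2}R^{-n}n!$ for some $c>0$.
\end{theorem}

Noy~\cite{Noy} conjectured that an addable class is subcritical if and only if it excludes a planar graph. Georgakopoulos and Wagner~\cite{GW} disproved the ``only if'' part, and Theorem~\ref{thm:blocks} contains the ``if'' part.

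Theorem~\ref{thm:main} also allows any two addable classes to be compared, even when their growth constants coincide. This extends the convergence law of~\cite{HMNT}.

\begin{corollary}\label{cor:logic}
The uniform random graph from a finite union of proper, addable, minor-closed classes obeys the MSO-convergence law.
\end{corollary}

The proof of Theorem~\ref{thm:blocks} runs as follows. The finiteness of $B''(R)$ lets us discard the graphs in which small separators cut off much of the vertex set. By the structure theorem of Robertson and Seymour, each remaining graph is a map on a surface, with small attachments, apex vertices and vortices. The attachments that are spread all over the surface define weights for a model of planar maps. If these weights are critical, then even a single crossing would make $B''(R)$ infinite. So the map is spherical, and it can be counted.

If the weights are subcritical, we cut the neighbourhood of each vortex into strips along leftmost geodesics. We then glue the two sides of every strip together. The result is a minor of the original graph, and the strip can be recovered from it using only two marked vertices. So $B''(R)<\infty$ forces long strips to be rare, and we deduce that these graphs are exponentially rare. Cutting and gluing along leftmost geodesics is an idea from map enumeration, and we take it from Bouttier and Guitter~\cite{BG}.

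Section~\ref{sec:prelim} collects the results we use from the literature. Section~\ref{sec:solid} contains the first reduction, and Section~\ref{sec:unique} a uniqueness lemma. The critical and subcritical cases are treated in Sections~\ref{sec:palettes} and~\ref{sec:sub}. We complete the proofs in Section~\ref{sec:proofs}, and close with some open questions.

\section{Notation and preliminaries}\label{sec:prelim}

Until Theorem~\ref{thm:blocks} has been proved, $\Gcal$ is a fixed class satisfying its hypotheses. Writing $b_n:=|\Bcal_n|R^n/n!$, we thus have
\begin{equation}\label{eq:H}
\sum_n n^2b_n<\infty .
\end{equation}
We have $R>0$ by~\cite{NSTW}, and the graphs in $\Gcal_n$ have $O(n)$ edges.

The \emph{weight} of a family of labelled graphs, possibly with extra structure, is its exponential generating function evaluated at $R$. A graph may have an ordered list of \emph{boundary} vertices. These are neither labelled nor counted, and the other vertices are \emph{inner}. Weights multiply when graphs are glued along their boundaries.

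\begin{lemma}\label{lem:marks}
Fix $k$.
\begin{enumerate}
\item Consider the sides of separations of order at most $k$ of graphs in $\Bcal$, with the separator as boundary. Those with at most $n$ vertices have total weight $n^{O(1)}$.
\item Consider the connected graphs in $\Gcal$ with two marked vertices $z,z'$ of degree at most $k$ and no other cut vertex. They have finite total weight. Those with $z=z'$ still have finite weight when one more vertex is marked.
\end{enumerate}
\end{lemma}

\begin{proof}
Every edge of a $2$-connected graph can be deleted or contracted without leaving $\Bcal$. Given a side $J$, do this to edges with an end outside $J$ until only the vertices of $J$ remain. This gives a member of $\Bcal$ that differs from $J$ only by edges between boundary vertices, and (i) follows. In (ii) there are at most $2k$ blocks, and each contains one or two marks, so~\eqref{eq:H} applies.
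\end{proof}

\subsection{Preliminaries on maps}

A \emph{dissection} is a map, properly coloured in black and white, whose faces are quadrangles and hexagons, apart from some designated \emph{holes}. Its black vertices are \emph{nodes}. A cycle is \emph{short} if its length is at most $4$. A dissection is \emph{irreducible} if its faces are bounded by cycles and every short cycle bounds a face. (Holes do not count as faces.)

Irreducible quadrangulations of the sphere are the vertex--face incidence maps of $3$-connected plane graphs~\cite{MS}. A hexagon with nodes $a,b,c$ can be replaced by an octahedron from which the edges of the face $abc$ have been deleted, and this preserves irreducibility. So, if we call two nodes adjacent when they share a face, an irreducible dissection of the sphere behaves like a $3$-connected plane graph. No two nodes disconnect it. Three nodes leave at most two components, and if there are two then a $6$-cycle through these nodes separates them. The embedding is unique up to reflection.

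A hole of degree $\ell$ can be filled with $O(\ell)$ quadrangles so that every new short cycle bounds a face. To do so, attach a hexagon to each edge of the hole, with consecutive hexagons sharing one edge. Repeat this once, join a new central vertex to alternate vertices of the inner cycle, and replace the hexagons by octahedra. We call such a filling a \emph{plug}.

Give weight $x$ to nodes, $w$ to quadrangles and $u$ to hexagons. Let $F(x,w,u)$ count the irreducible dissections of the oriented sphere with at least four nodes, each divided by its number of automorphisms. Let $\Phi_\ell$ count the irreducible dissections of a $2\ell$-gon, not counting its boundary nodes.

A \emph{slice} is an irreducible dissection of a disc bounded by an edge and two shortest paths from its ends to a common vertex, the shorter path being the unique shortest one. Define power series $P,Q$ by
\begin{equation}\label{eq:PQ}
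P=w+xQ^2+ux(1+P)^3(1+xQ)^2,\qquad Q=w+P^2+u(1+P)^2(1+xQ)^3 .
\end{equation}

\begin{theorem}[\cite{BG}]\label{thm:BG}
Up to powers of $x$, the series $P$ and $Q$ count the slices of the two colour types. Moreover $\partial_w\Phi_3=3(P+Q)$, and each $\partial_w\Phi_\ell$ is bounded coefficientwise by a polynomial in $x^{\pm1},P,Q$.
\end{theorem}

This is the $4$-irreducible bipartite case of the slice recursion and the bijection for annular maps in~\cite{BG}. It is stated there for $x=1$, where~\eqref{eq:PQ} reads $P=w+P^2+u(1+P)^5$. The bijections respect the colouring, and we have kept track of the black vertices. For $u=0$, the system~\eqref{eq:PQ} is that of~\cite{MS}.

Consider points $(x,w,u)$ with $x,w>0$ and $u\ge0$. Such a point is \emph{subcritical} if $P,Q$ converge at a point that is larger in every coordinate. It is \emph{critical} if $P,Q$ converge there but it is not subcritical.

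A \emph{cone} is a dissection of a disc with a short boundary and a marked vertex $o$, in which every short cycle that does not enclose $o$ bounds a face.

\begin{corollary}\label{cor:maps}
\begin{enumerate}
\item If $F$ converges at points increasing to $(x,w,u)$, then this point is critical or subcritical. Decreasing a coordinate of a critical point makes it subcritical, and $F$ converges near every subcritical point.
\item Near a critical point we have $F=F_0+F_1\Theta^{5/2}$. Here $F_0,F_1,\Theta$ are analytic, $F_1\neq0$, and $\Theta$ vanishes at the point and has negative partial derivatives. (If $u=0$ the variable $u$ is omitted.) At the point, all $\partial_w\Phi_\ell$ are finite, and the terms of $\partial_wF$ with $v$ nodes have total weight of order $v^{-5/2}$.
\item At a subcritical point, the weight of the cones with $m$ edges is exponentially small in $m$. The same holds for the irreducible dissections of a fixed surface.
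\end{enumerate}
\end{corollary}

\begin{proof}
The system~\eqref{eq:PQ} is positive, strongly connected, nonlinear and aperiodic. So $P,Q$ are finite at the boundary of their domain and have square-root singularities there, and the boundary is where the Jacobian has spectral radius one~\cite[Section~2.2]{Drm}. Up to finitely many terms, $\partial_u\partial_wF=x^3(P+Q)$. A bounded local change gives any dissection a face of each degree, so $F$ has the same open domain of convergence as $P$ and $Q$. This gives (i). Integrating twice gives (ii) for $u>0$. For $u=0$ it is the known expansion for $3$-connected planar maps~\cite{BGW}.

Cutting a cone along the leftmost geodesics from its boundary to $o$ decomposes it into at most two slices. On a surface other than the sphere there is a non-contractible cycle of length $O(\sqrt m)$~\cite{AH}. Cut along it, plug the holes, and repeat until only spheres remain. The new vertices and faces, and the information needed to undo this, cost a factor $e^{o(m)}$. This gives (iii).
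\end{proof}

\subsection{Preliminaries on graph minors}

Let $A$ be an ordered set of vertices of $G$, the \emph{apices}, and let $N$ be a disjoint set, the \emph{nodes}. Suppose that each component of $G-A-N$ has at most three neighbours in $N$. Group these components, and the edges within $A\cup N$, according to the set of nodes to which they are attached. A group with $r$ nodes is an \emph{$r$-cell}, and its boundary consists of these nodes and $A$. Every node has a $1$-cell and there is one $0$-cell, which may be empty.

The \emph{incidence graph} joins each $2$-cell and $3$-cell to its nodes. Given an embedding of it, put a white vertex in each face and join this vertex to the nodes around the face. This yields a dissection $\Gamma$ whose faces are the $2$-cells and $3$-cells.

A $3$-cell is \emph{prime} if it cannot be refined. That is, one cannot declare a nonempty set of its inner vertices to be nodes so that the new cells have at most three nodes, and their incidence graph embeds in a disc with the three old nodes on the boundary. In particular, ignoring $A$:
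\begin{equation}\label{eq:prime}
\text{in a prime cell, one node and one inner vertex never separate the other two nodes.}
\end{equation}
A \emph{rendition} of $G$ consists of $A$, $N$ and an embedding in the oriented sphere such that $|N|\ge4$, $\Gamma$ is irreducible, and all $3$-cells are prime.

Let $s_0$ bound the order of the minimal excluded minors of $\Gcal$, of which there are finitely many. The \emph{type} of a cell is the set of graphs with at most $s_0$ inner vertices that can be obtained from it by deletions and contractions, keeping the boundary vertices distinct. For given $|A|$ there are finitely many types. Replacing a cell by another of the same type does not affect membership in $\Gcal$.

We use tangles as in~\cite{RS11}. A tangle of order $\theta$ in an embedded graph is \emph{respectful} if every simple closed curve that meets the graph in fewer than $\theta$ vertices bounds a disc containing the small side. Such a tangle defines a metric, the \emph{tangle distance}. It is the minimum of $\theta$ and half the length of a shortest closed walk in the vertex--face incidence map that meets or encloses both points~\cite{RS11}. When these notions are applied to cells, a $2$-cell is drawn as an edge and a $3$-cell as a triangle.

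A \emph{vortex of depth $p$} is a graph attached to nodes around one face, in which any two complementary arcs of these nodes can be separated by $p$ vertices. We use the structure theorem in the following form, for which see also~\cite{DT}.

\begin{theorem}[\cite{RS16,RS17}]\label{thm:RS}
For every function $f$ there are $p_0,k_0$ with the following property. If $G\in\Gcal$ has a tangle $\mathcal T$ of order at least $k_0$, then for some $p\le p_0$ it is the union of at most $p$ apices, at most $p$ vortices of depth $p$, and cells that are cellularly embedded in a surface of Euler genus at most $p$. The embedded graph has a respectful tangle of order at least $f(p)$ that is conformal with $\mathcal T$.
\end{theorem}

Conformal means that the two tangles agree on which side of a separation of low order is small. We normalise this structure by repeating two operations. The first is to refine a $3$-cell that is not prime. The second applies to a short cycle of $\Gamma$ that avoids the white vertices carrying vortices. We absorb everything that it encloses into the cells on its one or two nodes.

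Each operation lexicographically decreases the triple (number of vortices, number of vertices inside $3$-cells, size of $\Gamma$). Each alters only the small side of a separation of order at most three, so the tangle is retained. We may therefore assume that, away from the vortices, $\Gamma$ is irreducible and all $3$-cells are prime. The nodes of a cell there are \emph{free}, meaning that no smaller set separates them from the tangle.

\begin{theorem}[{\cite[(3.2)]{RS12}}]\label{thm:route}
For every surface and every $m$ there is $\theta$ with the following property. Consider a cellularly embedded graph with a respectful tangle of order at least $\theta$, and $m$ cells with free nodes at pairwise tangle distance at least $\theta$. Suppose that some pattern of connections among their nodes can be realised by disjoint trees in the surface, avoiding these cells. Then it can be realised by disjoint trees in the graph.
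\end{theorem}

Such trees also exist in $G$, since two disjoint trees cannot both pass through one cell.

Finally we need the Two Paths Theorem~\cite{RS9}. Given vertices $a,b,c,d$ of a graph, either there are disjoint paths from $a$ to $c$ and from $b$ to $d$, or the graph is a union of cells embedded in a disc with $a,b,c,d$ on the boundary in this order.

\section{Solid graphs}\label{sec:solid}

Fix $k\ge2$ and $t\ge2$, and put $\eta:=2^{-k-5}$. Let $G\in\Bcal_n$. A \emph{piece} is a vertex set $K$ with a set $X$ of at most $k$ neighbours, such that every component of $G[K]$, and some other component of $G-X$, is adjacent to all of $X$. A vertex is \emph{loose} if it lies in a piece of size between $t$ and $n/2$. We call $G$ \emph{solid} if it has at most $\eta n$ loose vertices. Let $b^*_n$ be the weight of the solid graphs in $\Bcal_n$.

\begin{lemma}\label{lem:rec}
Put $a_n:=n^2b_n$ and $\tilde a_j:=a_j+\dots+a_{j+k+1}$. There is $C_k$, independent of $t$, such that
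\begin{equation}\label{eq:rec}
a_n\le n^2b_n^*+C_k\sum_{t\le j\le n/2}\tilde a_j\,a_{n-j+1}.
\end{equation}
\end{lemma}

\begin{proof}
In a graph that is not solid, mark a loose vertex, in one of at least $\eta n$ ways. Choose a piece $K$ containing it, of size $j\in[t,n/2]$. Add a new vertex adjacent to all of $X$ to each of $G[K\cup X]$ and $G-K$. Both results are $2$-connected minors of $G$. The first has two marked vertices and the second has one, and together they determine the marked graph $G$ up to $k!$ choices. Hence $\eta n(b_n-b_n^*)=O\big(\sum_j\tilde a_j\,(n-j+1)b_{n-j+1}\big)$. Now multiply by $n\le2(n-j+1)$.
\end{proof}

\begin{lemma}\label{lem:giant}
Let $G$ be solid, let $n$ be large and let $|X|\le k$. Then $G-X$ has a component $C$ that misses at most $2\eta n$ vertices. At most $k+2^kt$ of the missed vertices are not loose.
\end{lemma}

\begin{proof}
No piece has size in $(\eta n,n/2]$. Group the components of $G-X$ by their neighbourhoods. Some group has more than $4\eta n$ vertices. If all its members had size at most $\eta n$, then a union of some of them would be a piece of size in $(\eta n,2\eta n]$. So there is a component $C$ with $|C|>\eta n$.

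Let $X'$ be the neighbourhood of $C$, and let $K\ne C$ be a component of $G-X'$. After deleting the neighbours of $K$, both $K$ and the component containing $C$ are pieces. Hence $|K|\le\eta n$. These components $K$, grouped by neighbourhood, form at most $2^k$ pieces, and as before each has size at most $\eta n$. Each of them is smaller than $t$ or consists of loose vertices.
\end{proof}

The components $C$ define a tangle of order $k+1$. We always use this tangle for a solid graph.

\section{Uniqueness of renditions}\label{sec:unique}

\begin{lemma}\label{lem:cut}
Fix a rendition of $G$ and put $H:=G-A$. Let $|X|\le3$, and let $K$ be a union of components of $H-X$, each adjacent to all of $X$. Suppose that $K$ contains a node and misses at least four nodes. Then $|X|=3$, and the nodes of $K$ are those on one side of a $6$-cycle of $\Gamma$ that passes through every node in $X$. Moreover, $K$ is not the set of inner vertices of a prime $3$-cell on $X$.
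\end{lemma}

\begin{proof}
Call a cell \emph{broken} if it has one node in $K$ and another outside $K\cup X$. A broken $2$-cell has an inner vertex in $X$, and by~\eqref{eq:prime} a broken $3$-cell has at least two. Let $X'$ consist of the nodes in $X$ and the nodes of broken cells that are not in $K$. Then $|X'|\le|X|$, and $X'$ separates the nodes of $K$ from the remaining nodes. So $|X'|=3$, and the $6$-cycle exists.

Each part of $K$ that lies in a cell belongs to a cell having a node in $K$. Indeed, otherwise some component of $K$ would lie in a $3$-cell on $X'$. This cell and the two sides of the $6$-cycle would give a $K_{3,3}$ minor of the incidence graph.

Now truncate the broken cells at $X$, so that $X$ takes the place of $X'$. The drawing inside the $6$-cycle becomes a refinement of the cell formed by $K$.
\end{proof}

\begin{corollary}\label{cor:unique}
Consider two renditions of $G$ with the same apices. Either they agree up to reflection, or all but at most three nodes of one of them are inner vertices of a single cell of the other.
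\end{corollary}

\begin{proof}
If the node sets differ, then some cell of one rendition has a node of the other as an inner vertex. If it is the $0$-cell, it contains all these nodes. Otherwise apply Lemma~\ref{lem:cut} to the inner vertices of this cell.
\end{proof}

\section{Palettes}\label{sec:palettes}

From now on we only consider cells in which every inner vertex has two paths to the boundary that meet only in that vertex. All cells of $2$-connected graphs have this property.

Let $\Pi$ be a set of types of $1$-cells, $2$-cells and prime $3$-cells over a common apex set $A_\Pi$. We require that $\Pi$ is closed under cyclic shifts of the nodes, that it contains the types of the empty $1$-cell and of a single edge, and that every apex has a neighbour in some cell of $\Pi$.

An \emph{assembly} is a graph obtained by arranging cells of $\Pi$ on the oriented sphere, with their nodes in clockwise order. We do not require irreducibility. We call $\Pi$ a \emph{palette} if all its assemblies belong to $\Gcal$. A $0$-cell is \emph{compatible} with $\Pi$ if its union with every assembly belongs to $\Gcal$.

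If there is a palette then $\Gcal$ contains all planar graphs. Since $\Gcal$ excludes some complete bipartite graph, $|A_\Pi|$ is bounded, and there are finitely many palettes.

Let $x(s),w(s),u(s)$ be the exponential generating functions, evaluated at $Rs$, of the $1$-cells, $2$-cells and prime $3$-cells of $\Pi$. In $x(s)$ we also count the node. We omit the argument when $s=1$.

\subsection{The weights of a palette}

\begin{lemma}\label{lem:palette}
Let $\Pi$ be a palette.
\begin{enumerate}
\item The cells of $\Pi$ and the compatible $0$-cells have finite weight, even with a marked vertex. If $b_n=O(n^{-7/2})$, then those with $j$ inner vertices have weight $O(j^{-5/2})$.
\item The point $(x,w,u)$ is critical or subcritical, and we name $\Pi$ accordingly. No type can be added to a critical palette.
\item Suppose that $\Pi$ is critical, and consider renditions with cells in $\Pi$ and empty $0$-cell. For some $c>0$, those with $v$ nodes in which some type of $\Pi$ occurs fewer than $cv$ times have weight $e^{-\Omega(v)}$. Those with a node of degree at least $\Lambda$ in $\Gamma$ have weight $e^{-\Omega(\Lambda)}$.
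\end{enumerate}
\end{lemma}

\begin{proof}
Put the cell in a large assembly and contract the rest, apart from the apices, to one vertex $z$ adjacent to the whole boundary. Then (i) follows from Lemma~\ref{lem:marks}(ii) and its proof.

A bounded change to a rendition makes every type occur twice, in disjoint places, and then its graph is in $\Bcal$. By Corollary~\ref{cor:unique}, a rendition is determined by its graph, its apices, four nodes and an orientation. So $F(x(s),w(s),u(s))$ converges for $s<1$, and (ii) follows from Corollary~\ref{cor:maps}(i).

Halving the weight of one type gives a subcritical point, which proves the first part of (iii). Given a node of degree $\Lambda$, choose $j\ge3$ of its edges and split the node along them into $j$ nodes. Join these to a new white vertex, creating $j$ quadrangles. The result is irreducible, and it determines the original once the new vertex is marked. Summing over the choices multiplies the weight by $\sum_{j\ge3}\binom\Lambda jx^{j-1}w^j$. Since dissections with one mark have finite weight, the second part follows.
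\end{proof}

\begin{lemma}\label{lem:feature}
Let $\Pi$ be a critical palette.
\begin{enumerate}
\item For every type $\tau\notin\Pi$ of $1$-cell, $2$-cell or prime $3$-cell over $A_\Pi$, some assembly with one additional cell of type $\tau$ is not in $\Gcal$.
\item Some assembly with one pair of crossing edges is not in $\Gcal$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an irreducible dissection of the sphere with $v$ nodes and one hole, bounded by a cycle of length at most $10$. Call the hole \emph{exposed} if no other cycle of length at most $10$ encloses it together with at most $v/4$ nodes. Let $g_v$ be the weight of these dissections. For large $v$ an exposed hole has degree $8$ or $10$, since otherwise we could add to it a face that meets it in a single path.

Given a dissection with $v$ nodes and a marked quadrangle, take a maximal disc around the quadrangle with perimeter at most $10$ and with $j\le v/2$ inner nodes. By Corollary~\ref{cor:maps}(ii), the possible contents of the disc have weights $\phi_j$ with $\sum_j\phi_j<\infty$. If $j>v/4$, we plug the hole left by the disc, and see that this case has weight $o(v^{-5/2})$. If $j\le v/4$, the hole is exposed. Hence $\sum_{j\le v/4}\phi_jg_{v-j}=\Omega(v^{-5/2})$, and so
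\begin{equation}\label{eq:exposed}
\sum_v v^2g_v=\infty .
\end{equation}

Suppose that (i) or (ii) fails. In case (i), fill the exposed hole with a fixed plug, modified to contain a cell of type $\tau$. In case (ii), use a plug containing a $4\times4$ grid whose four central vertices are not enclosed by any $6$-cycle of the plug, and add both diagonals of the central square.

Fill the other faces and nodes with independent cells of $\Pi$, chosen in proportion to their weights. Apply Lemma~\ref{lem:palette} and the law of large numbers. Apart from an exponentially small weight, we get with probability at least $1/2$ a graph in $\Bcal$ with $n=\Theta(v)$ vertices, in which every cell has size $o(n)$ and every apex has degree $\Omega(n)$. We claim that each graph arises $O(1)$ times in this way. Then~\eqref{eq:exposed} contradicts~\eqref{eq:H}.

There are $O(1)$ choices for the apices, since the graph has $O(n)$ edges. Given these, there are $O(1)$ renditions with $\Omega(n)$ nodes, since different node sets share at most three vertices. In case (i) the cell of type $\tau$ then locates the plug.

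In case (ii) it remains to locate the crossing, after which we delete one diagonal and argue as before. Compare two constructions of the same graph with the same apices. By Lemma~\ref{lem:cut} and exposedness, no central vertex of the first grid lies in a set of size $o(n)$ with at most three neighbours outside $A_\Pi$. So all four central vertices are nodes of the second construction. They are pairwise adjacent, and all are adjacent to the outer cycle of the first grid. This gives a $K_5$ minor in a planar incidence graph, unless the second crossing uses an edge of the first grid. So there are $O(1)$ choices.
\end{proof}

\subsection{The palette of a solid graph}

Consider the structure given by Theorem~\ref{thm:RS}. Let $y$ be a vertex of $\Gamma$, and let $j$ be much smaller than the order of the tangle. Any two components of the set of vertices at $\Gamma$-distance at least $j$ from $y$ are separated by a closed curve through $y$ that meets $O(j)$ nodes. So all but one of these components are within tangle distance $O(j)$ of $y$. We denote the remaining one by $U_j(y)$.

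The next lemma confines the rare types to a few small regions. A structure theorem in this spirit is proved in~\cite{PPTW}.

\begin{lemma}\label{lem:normal}
For every sufficiently fast-growing function $g$ there is $d_0$ such that the following holds for all large $k$. Every large solid graph has a structure as in Theorem~\ref{thm:RS}, an integer $d$ with $p\le d\le d_0$, a palette $\Pi$ with $A_\Pi\subseteq A$, and at most $d$ vertices of $\Gamma$, called \emph{centres}, such that:
\begin{enumerate}
\item the order of the respectful tangle and the tangle distances between centres are at least $g(d)$;
\item every vortex, and every embedded cell not in $\Pi$, avoids $U_d(y)$ for some centre $y$;
\item apart from the edge and the empty $1$-cell, and up to symmetry, every type of $\Pi$ occurs in $g(d)$ cells at pairwise tangle distance at least $g(d)$.
\end{enumerate}
Here symmetry means cyclic shifts, and also reflection if the surface is not orientable.
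\end{lemma}

\begin{proof}
Call a type \emph{$r$-spread} if it occurs in $r$ cells at pairwise tangle distance at least $r$. Given $p$, take a rapidly increasing sequence $p\ll r_1\ll r_2\ll\cdots$. The number of types is bounded in terms of $p$. So there is a bounded $i$ such that every $r_i$-spread type is $r_{i+1}$-spread. Let these types generate $\Pi$, and let $A_\Pi$ be the set of apices that they use.

The other cells and the vortices are covered by balls of radius $r_i$, whose number is bounded in terms of $r_i$. As long as two centres are not far enough apart compared with the current radius, discard one of them and increase the radius. This ends with a radius $d_1$ that is bounded in terms of $r_i$. We choose $r_{i+1}$ large compared with this bound, and $f(p)$ larger than all the $r_i$ that can occur.

For each centre, take a closed walk $W$ of length at most $2d_1$ that meets or encloses it, with maximal inside. Any other such walk meets $W$ or lies inside $W$. So, after moving the centre to a vertex of $W$, property (ii) holds with a suitable $d$ bounded in terms of $d_1$.

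For each of the finitely many candidates for $\Pi$ that are not palettes, fix an assembly outside $\Gcal$. If $g(d)$ is large, then Theorem~\ref{thm:route} and (iii) produce this assembly as a minor of $G$, up to the types of its cells. Hence $\Pi$ is a palette.
\end{proof}

\subsection{The critical case}

\begin{proposition}\label{prop:critical}
Suppose that the palette $\Pi$ in Lemma~\ref{lem:normal} is critical. Then $G$ has a rendition with apex set $A_\Pi$, whose $0$-cell is compatible and whose other cells are in $\Pi$. Every cell has at most $n/10$ vertices.
\end{proposition}

\begin{proof}
Fix one witness for each assertion of Lemma~\ref{lem:feature} and for each incompatible type of $0$-cell. Let $W_r$ be the assembly obtained from the $r\times r$ grid by placing one cell of each type of $\Pi$ in every face, linked to the grid by disjoint paths. Here $r$ is large compared with all the witnesses.

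By Theorem~\ref{thm:route}, $G$ contains a model of $W_{r'}$ for some $r'\gg r$, whose cells are far apart. A large grid in a surface of bounded genus has many disjoint subgrids that lie in discs~\cite{Tho}. So a model of $W_r$ lies in a disc that contains no vortex and only cells of $\Pi$. For the moment, replace the cells in this disc by edges and octahedra, so that it carries a plane graph.

Take three well-separated concentric cycles $C_1,C_2,C_3$ of the grid, with $C_1$ innermost and surrounding a large subgrid. Delete $A_\Pi$ and the inside of $C_1$, and apply the Two Paths Theorem to the four corners of $C_1$. Two crossing paths, together with the inside of $C_1$, would yield the witness for Lemma~\ref{lem:feature}(ii) as a minor of $G$. So the remaining graph is a union of cells embedded in the plane.

Contract the part of this graph inside $C_2$ that is connected to $C_1$ to a vertex $b$. It is highly connected to the grid, so it is a node. Apart from $b$, a cell at $b$ can contain only a segment of $C_2$ and bridges of $C_2$ that do not reach $C_3$. These lie in the old disc, so we can redraw the cell as it was drawn there. The neighbours of $b$ now occur around it in their order on $C_2$, and we can replace $b$ by the old drawing of the inside of $C_2$. This embeds $G-A_\Pi$ in the sphere as a union of cells.

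Restore the cells of the disc, and normalise with respect to the tangle of the grid. The cells in the middle of $W_r$ are unaffected, since they are prime and $\Gamma$ was irreducible around them. We obtain a rendition, which we orient like $W_r$.

Any one of its cells is far from most cells of $W_r$. So by Theorem~\ref{thm:route} and Lemma~\ref{lem:feature}(i), it belongs to $\Pi$. The $0$-cell is compatible, since it meets $W_r$ only in apices. Finally, the cells of $W_r$ were far apart in the original tangle distance, so the grid lies on the large side of every separation defined by a cell. The bound on the sizes now follows from Lemma~\ref{lem:giant}.
\end{proof}

\section{The subcritical case}\label{sec:sub}

\begin{proposition}\label{prop:sub}
The function $g$ and the integer $k$ can be chosen so that, for every fixed $t$, the solid graphs in $\Bcal_n$ whose palette is subcritical have weight $e^{-\Omega(n)}$.
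\end{proposition}

Fix $d$ and a subcritical palette $\Pi$. Let $h$ be a large odd integer, to be chosen in terms of $d$, and let $g(d)$ be much larger than $h$. In this section, \emph{bounded} means bounded in terms of $d$ alone.

\subsection{Rings, rays and strips}

Fix a centre $y$. The \emph{level} of a vertex of $\Gamma$ is its distance from $y$ minus $d'$, where $d'\in\{d+10,d+11\}$ is chosen so that nodes have even level. Put $U:=U_{d'+h}(y)$. The following constructions take place in a disc around $y$, which we orient. The discs of different centres are disjoint.

For even $i$ with $0\le i<h$, the nodes of level $i$ separate $y$ from $U$ in $\Gamma$. A minimal separating set of them lies on a simple closed curve that passes from node to node through cells. Choosing a path in each of these cells gives a cycle of $G$, which we call \emph{ring $i$}. The rings are disjoint, since a cell has at most three nodes. The side of a ring that contains $U$ is \emph{above} it.

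The \emph{zone} $Z$ consists of the vortices and cells below ring $0$, including the $2$-cells and $3$-cells of the ring that have no node above it. It also contains $A\setminus A_\Pi$. The $1$-cells of the nodes on ring $0$ are left out. All embedded cells outside the zones are in $\Pi$.

Any two nodes of ring $0$ are joined below it by a path of length at most $2d'$ in $\Gamma$. Take the nodes of this path, a separator for each vortex on it, and $A\setminus A_\Pi$. This shows that
\begin{equation}\label{eq:depth}
\text{any two complementary arcs of ring $0$ are separated in $Z$ by a bounded set.}
\end{equation}
The set meets the ring only in the ends of the arcs.

From each edge leaving $U$, descend to ring $0$, always taking the first descending edge on the left. We call these paths \emph{rays}. Thus no descending edge leaves a ray on its left. Two rays that meet coincide from then on. Indeed, together with $U$ they enclose a region that does not contain $y$, and no descending edge enters this region from their meeting point.

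Let $c_1,\dots,c_m=c_0$ be the ends of the rays, in order along ring $0$. The arc from $c_{j-1}$ to $c_j$ lies between two consecutive rays, and the region between them is \emph{strip $j$}. For $m\ge2$ these rays start on a common face, either from one vertex or from two neighbours of a node of level $h+1$. We call this vertex or node the \emph{tip}, and extend both rays to it.

We next divide the zone among the strips. Split $c_0$ in two, along a descending path from it. For $1\le j<m$, consider the separations of $Z$ that have the ring up to $c_j$ on the left, the ring from $c_j$ on the right, and no other ring vertex in the separator. Take one of minimum order with minimal left side, and let $S_j$ be its separator.

By~\eqref{eq:depth} the sets $S_j$ are bounded, and by submodularity the separations are nested. So they divide $Z$ into parts $Z_1,\dots,Z_m$. By minimality, each vertex of $S_j\setminus\{c_j\}$ has a path to the ring on each side that avoids the rest of $S_j$.

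Let $J_j$ consist of $Z_j$ and the cells of strip $j$ outside the zone, with their edges to $A_\Pi$. Its boundary consists of $A_\Pi$, $S_{j-1}$, $S_j$ and the nodes of its two rays. The nodes of level at most $h-3$ on its first ray, together with their $1$-cells, are counted in the weight of $J_j$.

For each apex in $A_\Pi$, fix a path from it through embedded cells to the first cell of ring $h-1$ that it meets. By Lemma~\ref{lem:normal}(iii) we can start this path in $U$.

We call $J_j$ \emph{ordinary} if $m\ge4$ and $1<j<m$, none of these paths ends in the closed strip $j$, and no apex is an inner vertex of $J_j$. All but boundedly many of the $J_j$ are ordinary.

\subsection{Zipping}

To \emph{zip} two rays is to identify their vertices and edges level by level. The resulting path is a \emph{seam}. We either zip the two rays of a strip and keep the strip, or remove the strip and zip the gap. In both cases the levels are preserved, and no descending edge leaves a seam on its left.

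\begin{lemma}\label{lem:zip}
After zipping, let a short cycle bound a disc that contains no hole and no tip. Then the disc is a face.
\end{lemma}

\begin{proof}
Take a minimal counterexample. If no seam edge is inside it, then it was already present in $\Gamma$, and so it is a face. Otherwise a seam crosses it. By minimality the seam is not a chord of a $4$-cycle, since this would cut off a $2$-cycle. So the seam joins opposite vertices of the cycle, and its length is half that of the cycle. Both halves of the cycle are then descending paths, and one of them leaves the seam on its left.
\end{proof}

We need to recognise a seam from the graph alone. For this we prove a local relative of the uniqueness theorem for embeddings of large face-width~\cite{ST}.

A \emph{funnel} is a graph $H$ given as a union of cells, without apices, and a zone attached along ring $0$. The cells form an irreducible dissection of a disc, and the $3$-cells are prime. There are levels and rings $0,2,\dots,D$ as above, each ring containing a distinguished \emph{reference node}. We also require that any two complementary arcs of ring $12$ are separated below it by at most $q$ vertices.

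\begin{lemma}\label{lem:funnel}
Let $D$ be large in terms of $q$. Consider two funnel structures on $H$ with the same reference nodes, and a common node $v$ that lies above ring $D-2$ in both. Then the two structures have the same cells at $v$, and their incidence graphs have the same facial cycles through $v$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:cut} holds in a funnel, provided that $X$ contains a node above ring $10$ and $K$ contains none of the reference nodes of rings $2,4,6,8$. To see this, replace the zone by a plug. The set $X'$ misses one of these four rings. That ring contains a reference node, so it has no node in $K$, and the whole argument takes place above it.

Let $v'$ be a common node above ring $10$ in both structures. It follows that a cell at $v'$ in one structure has no node of the other as an inner vertex. So the cells at $v'$ agree, and their other nodes are again common.

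Let $C$ be a facial cycle through $v$ in the first incidence graph. Follow it from $v$ in both directions, until it reaches ring $12$ of the second structure. The part traversed is common to both incidence graphs.

Suppose first that this part is all of $C$. In the first structure $C$ has no chord, and each of its neighbours is connected to a low reference node by a path avoiding $C$. So in the second structure nothing lies on the side of $C$ away from the zone, and $C$ is facial.

Otherwise we obtain a path $C^\circ$ whose ends lie on ring $12$ of the second structure. There is a set $Y$ of at most $q$ vertices that, together with the nodes and cells of $C^\circ$, separates the left of $C^\circ$ from its right. We aim for a contradiction.

For $i=20,40,\dots$ up to $D-20$, take a subpath of $C^\circ$ that goes from level $i+8$ to level $i$ and stays between them. Levels and sides refer to the second structure. Edges leave this subpath on both sides, since the levels around a single face differ by at most two. So two such edges, on different sides, are consecutive along $C$ in the first structure. They lie on a facial cycle $C_i$ of the first structure. The part of $C_i$ outside $C$ joins left to right, so it meets $Y$.

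If $D$ is large, then two such cycles $C_i,C_{i'}$ therefore share a node $a$ outside $C$. Let $v_i,v_{i'}$ be nodes at which they meet $C$. In the first structure, $a,v_i,v_{i'}$ lie on a $6$-cycle near $v$. It cuts off an arc of $C$ between $v_i$ and $v_{i'}$ from the low reference nodes. Apply Lemma~\ref{lem:cut}, in the second structure, to the component containing this arc. It shows that $v_i$ and $v_{i'}$ lie on a common $6$-cycle there. This is impossible, as their levels differ by at least $8$.
\end{proof}

\subsection{Ordinary strips are rare}

Let $\sigma_h$ be the total weight of all graphs with boundary that occur as an ordinary $J_j$, for the given $d$, $\Pi$ and $h$.

\begin{lemma}\label{lem:light}
We have $\sigma_h\to0$ as $h\to\infty$.
\end{lemma}

\begin{proof}
Let $J=J_j$ be ordinary, and zip its rays from the tip $o$ down to ring $0$. By~\eqref{eq:depth}, complementary arcs of ring $12$ in the zipped strip are separated below it by a bounded number $q$ of vertices. Fix $D$ as in Lemma~\ref{lem:funnel}.

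\emph{Removing a cone.} The tip now has degree one, so it is enclosed by a short cycle. Let $\Delta_0$ be a maximal disc outside the zone that contains $o$ and has a short boundary. Let $i$ be the lowest level on this boundary.

If $i<h-10$, let $\Delta\subseteq\Delta_0$ be a minimal disc around $o$ bounded by a short cycle whose nodes lie on the boundary of $\Delta_0$. By minimality, each of its boundary nodes is connected inside $\Delta$ to the upper part of the seam. If $i\ge h-10$, let $\Delta$ be the face at $o$ when $o$ is a node, and let it be empty otherwise.

Let $J'$ be $J$ without the contents of $\Delta$. Call an even level $\ell$ a \emph{middle} level if $D<\ell<i-8$, and let $r$ be the number of middle levels.

By Lemma~\ref{lem:zip}, $\Delta$ is a cone or is empty. It has at least $h-2r-O(1)$ edges. Its seam is a leftmost geodesic from $o$, so it is determined by boundedly many marks. Let $\lambda_r$ be the total weight of the possible graphs $J'$ with $r$ middle levels. Corollary~\ref{cor:maps}(iii) gives
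\[
\sigma_h\le C\sum_{r\le h/2}\lambda_r\,e^{-c(h-2r)},
\]
with $C,c>0$ independent of $h$. So it suffices to show that each $\lambda_r$ is finite and that $\lambda_r\to0$.

\emph{Closing up $J'$.} Call the boundary vertices of $J'$ \emph{pins}, except for the ray nodes at middle levels. There are boundedly many pins. The \emph{lower} pins are the vertices of $S_{j-1}\cup S_j$ and the ray nodes of level at most $D$. The others, including $A_\Pi$, are the \emph{upper} pins.

Form a graph $J^*$ from $J'$ as follows. Identify the two ray nodes at each middle level. Add a vertex $z$ adjacent to the lower pins and a vertex $z'$ adjacent to the upper pins. If $r=0$, take $z=z'$.

We claim that $J^*$ is a minor of $G$. Each ring has an arc outside strip $j$ that joins the two ray nodes at its level. Since $m\ge4$, there is a strip that shares no node of level less than $h$ with strip $j$. Consecutive rings are connected within that strip, since otherwise its two rays would share a white vertex between these rings. We now make three groups of contractions.
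\begin{itemize}
\item Contract the outside arcs at the middle levels completely.
\item To obtain $z$, contract the interiors of the outside arcs at levels up to $D$, the connections between them, and the paths leading from $S_{j-1}$ and $S_j$ to ring $0$ outside $Z_j$.
\item To obtain $z'$, contract the interiors of the remaining outside arcs, the connections between them, and the interiors of the fixed paths from $A_\Pi$. If $i<h-10$, also include the part of the inside of $\Delta$ that is connected to the upper part of the seam.
\end{itemize}
This proves the claim, so $J^*\in\Gcal$.

If $r\ge1$, we associate a graph $H$ with $J^*$. Delete $z$, $z'$ and $A_\Pi$, and identify the remaining pairs of ray nodes. If $\Delta$ had two boundary nodes, join them by an edge. Absorb $\Delta_0$ into the cells on its boundary nodes. By Lemma~\ref{lem:zip} and the maximality of $\Delta_0$, the graph $H$ is a funnel, with the seam nodes of levels up to $D$ as reference nodes. Note that $H$ and its reference nodes depend only on $J^*$ and the roles of the pins.

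Only $z$ and $z'$ can be cut vertices of $J^*$. Indeed, since $G$ is $2$-connected, every inner vertex has paths to two distinct boundary vertices of $J'$ that are otherwise disjoint. All pins are adjacent to $z$ or $z'$. By the irreducibility of $H$, no single vertex separates two seam nodes with levels from $D$ to $i-6$, and an identified node separates nothing that one of its two copies did not already separate.

The graph $J^*$ has at least $r$ vertices, and its weight agrees with that of $J'$ up to a bounded factor. By Lemma~\ref{lem:marks}(ii), it remains to show that $J^*$, $z$, $z'$ and $r$ determine $J'$ up to boundedly many choices.

\emph{Recovering the seam.} Fix the roles of the pins, and assume that $r\ge1$. Let $v$ be the seam node just above the middle levels, and $v^+$ the next seam node above it. Both come from pins. They have at most two common white neighbours, so there are at most two choices for the corner through which the seam enters $v$. There are two choices of orientation at $v$.

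Consider two candidates for $J'$ that make the same choices. They give two funnel structures on $H$. They also give two seams, of the same length, from $v$ to the reference node of level $D$.

Follow the first seam from $v$. As long as it is a path in the second structure, its level there falls by at most one per step, so it stays above ring $D-2$. By Lemma~\ref{lem:funnel} and induction, the first seam is therefore a path in the second structure, with the same cells and the same cyclic orders along it. The same holds with the roles exchanged.

Both seams are thus descending paths in both structures. If they differed, then at their first divergence one would leave the other on its left. So they coincide, and cutting along the seam gives the same $J'$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sub}}

At every centre, remove the zone and the interiors of all strips. If $m\ge4$, zip the gaps left by strips $2,\dots,m-1$ at the levels up to $h-3$. Each zipped gap leaves a \emph{small hole}, of degree $6$ or $8$. Each centre also leaves one \emph{large hole}, of degree $O(h)$.

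The resulting dissection is irreducible. A short cycle that avoids $U$, for some centre, bounds a disc that contains no hole or tip, so Lemma~\ref{lem:zip} applies. Any other short cycle has all its levels at least $h-2$, so it is a cycle of $\Gamma$ and bounds a face. Plug the holes, and call the result $M$. All its cells are in $\Pi$.

We can recover $G$ from the following data.
\begin{itemize}
\item The dissection $M$ with its cells, and with the plugs marked. The large holes determine the levels, and the seams are the leftmost descending paths from the small holes.
\item For each ordinary strip, the graph $J_j$ and the way its copy of $S_j$ is matched with that of $J_{j+1}$.
\item The boundedly many other graphs $J_j$, the $0$-cell, and the identifications among their boundary vertices and the apices. By Lemma~\ref{lem:marks}(i) these contribute a factor $n^{O(1)}$.
\end{itemize}

The vertices are accounted for correctly. Zipping a gap loses one node at each even level up to $h-3$, and exactly these nodes, with their $1$-cells, are counted in the weight of $J_j$. So an ordinary strip contributes a factor at most $C\sigma_h$, where $C$ accounts for the small plug and the matching, and does not depend on $h$. Summing over the positions of the small holes, the graphs that give a particular $M$ have weight at most
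\begin{equation}\label{eq:top}
n^{O(1)}\,\mathrm{weight}(M)\,(1+C\sigma_h)^{4e(M)} .
\end{equation}
By Corollary~\ref{cor:maps}(iii) and Lemma~\ref{lem:light}, we can choose $h=h(d)$ so that the sum of~\eqref{eq:top} over all $M$ with $e(M)\ge\ell$ is $n^{O(1)}e^{-\Omega(\ell)}$. One choice works for all the finitely many palettes and surfaces.

Now choose $g$, and then choose $k$ larger than the boundary of any $J_j$ or cell that can occur. By conformality, each $J_j$ and each cell is on the small side of the separation that it defines. By Lemma~\ref{lem:giant}, it has at most $k+2^kt$ vertices that are not loose. As $G$ is solid, the number of cells of $M$ and strips is $\Omega(n)$. Hence $e(M)=\Omega(n)$, and the proposition follows. \qed

\section{The proofs of the main results}\label{sec:proofs}

\subsection{Counting renditions}

Call a rendition \emph{balanced} if it is as in Proposition~\ref{prop:critical}, for some critical palette.

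\begin{lemma}\label{lem:count}
The graphs in $\Bcal_n$ that have a balanced rendition have weight $O(n^{-7/2})$. If $b_n=O(n^{-7/2})$ and a critical palette exists, then this weight is asymptotic to $c\,n^{-7/2}$ for some $c>0$.
\end{lemma}

\begin{proof}
Fix a critical palette $\Pi$, and put $Y(s):=(x(s),w(s),u(s))$. By Lemma~\ref{lem:palette}(i), $Y$ is continuously differentiable on the closed unit disc. Since no type can be added to $\Pi$, it contains the path with two edges as a $2$-cell. So $|w(s)|<w(1)$ for all $s\ne1$ in the disc.

Let $F_{ijl}$ be a third partial derivative of $F$. By Corollary~\ref{cor:maps},
\[
F_{ijl}(Y(e^{\mathrm i\theta}))=c_{ijl}(1-e^{\mathrm i\theta})^{-1/2}+E(\theta),\qquad c_{ijl}>0 .
\]
Here $E$ is continuously differentiable away from $0$, with $E(\theta)=o(|\theta|^{-1/2})$ and $E'(\theta)=o(|\theta|^{-3/2})$. The $n$th Fourier coefficient of $E$ is $o(n^{-1/2})$, as one sees by bounding the integral directly for $|\theta|\le1/n$ and integrating by parts elsewhere. Hence
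\begin{equation}\label{eq:third}
[s^n]F_{ijl}(Y(s))\sim c_{ijl}(\pi n)^{-1/2}.
\end{equation}

Let $\zeta(s)$ count the compatible $0$-cells together with the apices. Count each node as part of its $1$-cell. Then the renditions with three marked vertices, in distinct cells other than the $0$-cell, are counted by
\begin{equation}\label{eq:spread}
\zeta(s)\,s^3\sum_{i,j,l}F_{ijl}(Y(s))\,Y_i'(s)Y_j'(s)Y_l'(s).
\end{equation}
In a balanced rendition, a constant proportion of all triples qualify. Moreover, the three marked cells and the $0$-cell contain at most $2n/5$ vertices. So~\eqref{eq:third} gives the first assertion.

Now suppose that $b_n=O(n^{-7/2})$. The coefficients of $\zeta$ and of the $Y_i'$ are then $O(j^{-3/2})$. So the $n$th coefficient of~\eqref{eq:spread} is asymptotic to $c_\Pi n^{-1/2}$, with $c_\Pi>0$.

Call a rendition \emph{typical} if it satisfies the following conditions, where $v$ is the number of nodes:
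\begin{enumerate}
\item all cells have at most $n^{0.9}$ vertices;
\item $v\ge n^{0.95}$;
\item every type of $\Pi$ occurs at least $cv$ times, and all nodes have degree at most $n^{0.01}$ in $\Gamma$.
\end{enumerate}
Replacing a large cell by a fixed small one, we see that violations of (i) contribute
\[
O\Big(n\sum_{n^{0.9}\le j\le n}j^{-5/2}(n-j+1)^{-1/2}\Big)=o(n^{-1/2})
\]
to~\eqref{eq:spread}. Suppose that (i) holds and (ii) fails. Then $O(n^{0.95})$ independent cell sizes, of bounded mean and each at most $n^{0.9}$, add up to $n-O(n^{0.9})$. By Bernstein's inequality this has superpolynomially small probability. Given (ii), violations of (iii) are negligible by Lemma~\ref{lem:palette}(iii).

In a typical rendition almost all triples qualify. So the typical renditions have weight $(c_\Pi+o(1))n^{-7/2}$, and the other balanced ones have weight $o(n^{-7/2})$.

The graph of a typical rendition is in $\Bcal$. Its apices are exactly its vertices of degree at least $n^{0.94}$. By (i), (ii) and Corollary~\ref{cor:unique}, the graph also determines the nodes, and the embedding up to reflection. An order of the apices and an orientation then determine $\Pi$, as the set of types that occur. So each such graph is counted exactly $2\,|A_\Pi|!$ times when we sum over all critical palettes. The lemma follows, with $c=\sum_\Pi c_\Pi/(2\,|A_\Pi|!)$.
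\end{proof}

\subsection{Proof of Theorem~\ref{thm:blocks}}

Fix $g$ and $k$ as in Proposition~\ref{prop:sub}, and let $\eps>0$ be small. By~\eqref{eq:H} we can choose $t$ so that $C_k\sum_{j\ge t}\tilde a_j\le\eps$.

Suppose first that there is no critical palette. Then $b_n^*=e^{-\Omega(n)}$. Put $T_N(s):=\sum_{t\le n\le N}a_ns^n$ and $\delta:=\sum_{n\ge t}a_n$, so that $0<\delta\le\eps/C_k$. Use~\eqref{eq:rec} for large $n$, and continuity for the finitely many other terms. This gives $s_1>1$, independent of $N$, such that
\[
T_N(s)\le2\delta+(k+2)C_k\,T_N(s)^2\qquad\text{for }1\le s\le s_1 .
\]
If $\eps$ is small, this excludes $T_N(s)=4\delta$. Since $T_N(1)\le\delta$, we get $T_N(s_1)<4\delta$ for all $N$. So $B$ converges at $Rs_1>R$, which is a contradiction. Hence a critical palette exists, and $\Gcal$ contains all planar graphs.

By Propositions~\ref{prop:critical} and~\ref{prop:sub} and Lemma~\ref{lem:count}, we have $b_n^*=O(n^{-7/2})$. So~\eqref{eq:rec} gives
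\[
a_n\le O(n^{-3/2})+\eps\max_{n/2\le m<n}a_m .
\]
For $\eps<2^{-3/2}$, induction yields $b_n=O(n^{-7/2})$.

Now~\eqref{eq:rec} shows that $b_n-b^*_n\le C\eps n^{-7/2}$, with $C$ independent of $\eps$. With $c$ as in Lemma~\ref{lem:count}, we obtain
\[
c-o(1)\le n^{7/2}b_n\le c+C\eps+o(1).
\]
Since $c$ does not depend on $\eps$, the theorem follows. \qed

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:logic}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A graph belongs to an addable minor-closed class if and only if all its blocks do. So the exponential generating functions $C$ of $\Ccal$ and $G$ of $\Gcal$ satisfy $zC'(z)=z\varphi(zC'(z))$ and $G=e^C$, where $\varphi:=e^{B'}$. For $\nu>1$ the result is in~\cite{DFKKR}.

Let $\nu\le1$, so that Theorem~\ref{thm:blocks} applies. Let $\xi$ have probability generating function $\varphi(Rs)/\varphi(R)$. Its mean is $\nu$. Exponentiating a series with summable, regularly varying coefficients multiplies them asymptotically by a constant~\cite{CNW}. Hence $\Pee(\xi=j)\sim c_1j^{-5/2}$ for some $c_1>0$.

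Let $\xi_1,\xi_2,\dots$ be independent copies of $\xi$, and put $\gamma:=\varphi(R)/R$. Lagrange inversion gives
\[
|\Ccal_n|=R\,n^{-2}\gamma^nn!\;\Pee(\xi_1+\dots+\xi_n=n-1).
\]
If $\nu=1$, this probability is asymptotic to a positive multiple of $n^{-2/3}$, by Gnedenko's local limit theorem for the stable law of index $3/2$. If $\nu<1$, it is asymptotic to $c_1n((1-\nu)n)^{-5/2}$, by Doney's local large deviation theorem~\cite{Don}. This gives the formula for $|\Ccal_n|$. A second application of~\cite{CNW} gives that for $|\Gcal_n|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:logic}]
Every intersection of the given classes is again proper, addable and minor-closed. By Theorem~\ref{thm:main}, one of the classes has the largest order of growth, and the ratio of the size of each intersection to the size of this class converges. By~\cite{HMNT}, the proportion of graphs in each intersection that satisfy a given MSO sentence converges. The result follows by inclusion and exclusion.
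\end{proof}

\section{Discussion and further work}

{\bf Which exponent occurs.}
The proof does not compute $\nu$, so it does not tell us which of the three cases holds for a given class that contains all planar graphs. It would be interesting to decide this for the $K_5$-minor-free and $K_6$-minor-free graphs. The exponent $8/3$ requires the exact equality $\nu=1$, and we know of no minor-closed class for which this holds.

\medskip
{\bf The shape of the random graph.}
If $\nu>1$, the rescaled random connected graph converges to the Brownian continuum random tree~\cite{PSW}. If $\nu\le1$, the proof of Lemma~\ref{lem:count} shows that almost every large block is a planar map with small attachments and boundedly many apices. This description should give access to the local limit and the number of edges.

\medskip
{\bf Classes that are not addable.}
Theorem~\ref{thm:blocks} gives no asymptotics when $B''(R)=\infty$. This is harmless for addable classes, but it is the case that arises for graphs on a fixed surface other than the sphere. We do not know whether every proper minor-closed class obeys the first order convergence law. A comparison of the sizes of arbitrary minor-closed classes, like the one behind Corollary~\ref{cor:logic}, would be a natural first step.

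\end{document}
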